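# Quantum invariants of 3-manifolds are algebraic integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum invariant of a closed 3-manifold with a coloured link is an algebraic integer for every modular category, semisimple or not. This covers the Reshetikhin–Turaev invariants and the Hennings–Kauffman–Radford invariants of factorizable ribbon Hopf algebras. We also prove integrality of the associated mapping class group representations, and of the braid group representations of every braided finite tensor category. No integral form of the category is needed. A failure of integrality would produce nonzero multivalued 1-forms on configuration spaces, through harmonic maps to a $p$-adic building. We show that the fusion rules force these forms to vanish.

## 1. Introduction

All tensor categories are over $\mathbb C$. A *modular category* is a finite ribbon tensor category with nondegenerate braiding. We do not assume semisimplicity.

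Let $\mathcal C$ be modular, with coend $\mathbf H$ and integral $\Lambda$. Let $F_\Lambda$ be the resulting evaluation of links [Ly], and let $\Delta_\pm$ be its values on the $\pm1$-framed unknots. Scale $\Lambda$ so that $\Delta_+\Delta_-=1$, and put $\delta=\Delta_+$. Suppose $M$ is obtained by surgery on $J\subset S^3$, and $L\subset M$ is a framed oriented link coloured by objects of $\mathcal C$. The quantum invariant is
$$I_{\mathcal C}(M,L)=\delta^{-\operatorname{sign}(J)}F_\Lambda(J\cup L),\qquad I_{\mathcal C}(S^3)=1 .$$
For semisimple $\mathcal C$, this is $\sqrt{\dim\mathcal C}$ times the Reshetikhin–Turaev invariant as normalized in [Tu]. For the modules over a factorizable ribbon Hopf algebra, it is the Hennings–Kauffman–Radford invariant.

Pfeiffer [Pf] unified these two invariants using weak Hopf algebras. He stressed modular categories with no known relation to quantum groups, and named categorification as a goal. A basic prerequisite for categorification is that the invariants be integral.

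### Previous results

For quantum groups, integrality has been proved in the following cases.

* **Roots of unity of prime order:** Murakami [Mu], Masbaum–Roberts [MR], Masbaum–Wenzl [MW], and Lê [Le] for the projective invariants of all simple Lie algebras. Lattices invariant under mapping class groups at such roots are studied in [MR, Gi, CL].
* **Integral homology spheres:** Habiro–Lê [HL], for all simple Lie algebras and roots of unity of arbitrary order.
* **All 3-manifolds and all roots of unity:** Beliakova–Chen–Lê [BCL], for $SU(2)$ and $SO(3)$.

Chen–Kerler [CK] proved integrality of Hennings theories for suitable Hopf algebras given over a Dedekind ring.

These results start from an integral form of the algebraic input, which in general is unavailable. Semisimple Hopf algebras need not have Hopf orders [CM], and modular fusion categories need not be defined over cyclotomic fields [GSY]. For arbitrary modular fusion categories, Godfard [Go] proved that the mapping class group representations carry Hodge structures. Theorem B below is the counterpart of that result at the finite primes.

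### Results

**Theorem A.** Let $X$ be an object of a braided finite tensor category. The automorphism of $X^{\otimes n}$ defined by any braid satisfies a monic polynomial with integer coefficients.

**Theorem B.** Let $\mathcal C$ be a modular category and $\Sigma$ a closed connected oriented surface with coloured framed points. In the quantum representation of the mapping class group of $\Sigma$, all eigenvalues are algebraic units. If $\mathcal C$ is semisimple, the representation preserves a lattice over the ring of integers of a number field.

The operators in Theorem B are defined up to powers of $\delta$, which is a root of unity.

**Theorem C.** For every modular category $\mathcal C$, every closed connected oriented 3-manifold $M$ and every coloured framed link $L\subset M$, the number $I_{\mathcal C}(M,L)$ is an algebraic integer.

To our knowledge, Theorem C is new already for higher-rank quantum groups at general roots of unity of composite order. Section 8 gives consequences for Turaev–Viro invariants and for the Property F conjecture.

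### Method

The use of harmonic maps to buildings to prove integrality goes back to Gromov–Schoen [GS], and was developed by Katzarkov, Zuo, Eyssidieux and Klingler; see [BKT]. It is usually applied to varieties with no symmetric differentials. Configuration spaces have many such differentials, so we instead compare them for different numbers of points.

Section 3 describes how the differentials behave when points collide. Section 4 shows that they vanish. Its first step is a form of the principle that functions on the Ran space are constant, which comes from the work of Beilinson–Drinfeld [BD]. Sections 5–7 pass from braids to mapping classes, and then to 3-manifolds through open books.

## 2. Bounded groups

A *$p$-adic field* is a finite extension of $\mathbb Q_p$. A matrix is *quasi-unipotent* if its eigenvalues are roots of unity. The following facts are standard.

**Lemma 2.1.**

(a) Let $k\subset\mathbb C$ be a finitely generated field, and suppose $\xi\in k$ is not an algebraic integer. Then $k$ embeds in a $p$-adic field in which $|\xi|>1$.

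(b) Let $K$ be a $p$-adic field. A finitely generated subgroup of $GL_r(K)$ is bounded if and only if all eigenvalues of its elements have absolute value at most $1$.

(c) Let $k$ be a number field. A finitely generated subgroup of $GL_r(k)$ all of whose eigenvalues are algebraic integers preserves an $\mathcal O_k$-lattice.

*Proof.* (a) If $\xi$ is algebraic, take a suitable finite place of $\mathbb Q(\xi)$. Otherwise send $\xi$ to a large transcendental element of $\mathbb Q_p$. The embedding extends to $k$ after a finite extension of the target, because $\mathbb Q_p$ has infinite transcendence degree.

(b) Necessity is clear. For sufficiency, extend $K$ so that the group is block triangular with absolutely irreducible diagonal blocks. By Burnside's theorem, the entries of a diagonal block are fixed linear combinations of traces of group elements in that block. So the diagonal blocks are bounded and preserve lattices. Rescaling these lattices makes the off-diagonal blocks of the finitely many generators integral.

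(c) The group lies in $GL_r(\mathcal O_k[1/N])$ for some $N$. By (b) at the primes dividing $N$, its entries have a common denominator. ∎

## 3. Spectral forms of $p$-adic local systems

Fix a $p$-adic field $K$. Let $\mathcal N$ be the space of ultrametric norms on $K^r$, that is, the enlarged Bruhat–Tits building of $GL_r(K)$. A basis $(e_j)$ gives an *apartment* $\mathbb R^r$, consisting of the norms $\|\sum c_je_j\|=\max_j|c_j|e^{y_j}$. We use the following standard properties [Pa].

* $\mathcal N$ is a complete CAT(0) space and a countable union of closed convex cells. On a cell, the coordinates of two apartments differ by a permutation and a translation.
* Any two cells lie in a common apartment. Given a subspace of $K^r$, each cell lies in an apartment whose basis contains a basis of that subspace.
* $GL_r(K)$ acts isometrically and cocompactly, with discrete orbits. The pointwise stabilizer of a bounded set is open. A subgroup is bounded if and only if it fixes a point.

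A *norm* on a rank $r$ local system is an equivariant locally Lipschitz map from the universal cover to $\mathcal N$.

### 3.1. Curves

Let $S$ be a smooth complex algebraic curve. Let $\mathcal L$ be a $K$-local system on $S$ with quasi-unipotent monodromy at the punctures. Call a norm *capped* if it is locally constant near the punctures. Capped norms exist, because each local monodromy fixes a point of $\mathcal N$ and norms can be patched along geodesics.

On the preimage of a cell, a norm $u$ has Lipschitz coordinates $u_1,\dots,u_r$. Hence the unordered tuple of $(1,0)$-forms $\partial u=\{\partial u_1,\dots,\partial u_r\}$ is well defined almost everywhere. Put
$$E(u)=\int_S\sum_j|du_j|^2,\qquad e(S,\mathcal L)=\inf_u E(u).$$
We compare tuples by the $L^2$ distance, minimizing pointwise over permutations, with $|\partial f|=|df|$ for real $f$.

Let $w$ be the pointwise midpoint of two norms $u$ and $v$. In a common apartment, $4|dw|^2+|du-dv|^2=2|du|^2+2|dv|^2$. Therefore
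$$\operatorname{dist}(\partial u,\partial v)^2\le 2E(u)+2E(v)-4e(S,\mathcal L).\tag{3.1}$$
So $\partial u$ converges in $L^2$ along every minimizing sequence, to a limit independent of the sequence. We denote this limit by $\eta(S,\mathcal L)$.

**Lemma 3.1 (capping).** For every $\varepsilon>0$ there is $\kappa>0$ with the following property. If a norm on $S^1\times[0,1]$ has energy less than $\kappa$, then its restriction to some circle $S^1\times\{s\}$ extends to a capped norm on a half-infinite cylinder with energy less than $\varepsilon$.

*Proof.* Some circle has energy less than $\kappa$. It lifts to a path of length at most $\sqrt{2\pi\kappa}$ from a point $y$ to $gy$, where $g$ is the monodromy.

If $d(y,gy)$ is small, then $g$ has a fixed point near $y$, uniformly in $g$ and $y$. Otherwise cocompactness gives counterexamples $(g_n,y_n)$ with $y_n\to y_\infty$ and $g_ny_\infty\to y_\infty$. Discreteness of orbits then gives $g_ny_\infty=y_\infty$ for large $n$, a contradiction.

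Now contract the path to this fixed point along geodesics, over a cylinder of length one. ∎

In particular, $e(S,\mathcal L)$ is also the infimum over capped norms.

**Lemma 3.2.** For an exact sequence $0\to\mathcal L'\to\mathcal L\to\mathcal L''\to0$, we have $\eta(S,\mathcal L)=\eta(S,\mathcal L')\sqcup\eta(S,\mathcal L'')$.

*Proof.* A norm $u$ on $\mathcal L$ induces a sub-norm $u'$ and a quotient norm $u''$. Using apartments adapted to $\mathcal L'$, we get $\partial u=\partial u'\sqcup\partial u''$.

Conversely, let $u'$ and $u''$ be capped norms. Describe $\mathcal L$ by finitely many block triangular transition matrices, on charts where $u'$ and $u''$ have bounded images. After rescaling $\mathcal L'$, the off-diagonal blocks are as small as we wish. They then act trivially on the values of $u'\oplus u''$, which is therefore a norm on $\mathcal L$.

Thus $e(S,\mathcal L)=e(S,\mathcal L')+e(S,\mathcal L'')$, and a minimizing sequence for $\mathcal L$ induces minimizing sequences for $\mathcal L'$ and $\mathcal L''$. ∎

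A *harmonic* norm minimizes energy under compactly supported changes.

**Lemma 3.3.** A harmonic norm $u$ of finite energy satisfies $\partial u=\eta(S,\mathcal L)$.

*Proof.* Let $v$ be capped, and write each end of $S$ as $S^1\times[0,\infty)$ with coordinate $s$. Let $w_T$ equal $v$ up to $s=T$, equal $u$ beyond $s=2T$, and interpolate linearly along geodesics in between. For large $T$,
$$E(u)\le E(w_T)\le E(v)+C\,E(u|_{s\ge T})+\frac{C}{T^2}\int_{T\le s\le2T}d(u,v)^2 .$$
The function $d(u,v)$ has finite Dirichlet integral. By Cauchy–Schwarz, $\int_{S^1\times\{s\}}d(u,v)^2=o(s)$. Both error terms therefore tend to zero, and $E(u)=e(S,\mathcal L)$. ∎

Next consider a proper flat family of curves over a disc, smooth for $t\ne0$ and nodal at $t=0$. Choose finitely many disjoint sections avoiding the nodes. Let $S_t$ be the fibre with the sections and nodes removed. Let $\mathcal L$ be a local system on $\bigcup_{t\neq0}S_t$ whose monodromy about the sections and the vanishing cycles is quasi-unipotent. Transport along real $t>0$ gives a local system $\mathcal L_0$ on $S_0$.

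**Lemma 3.4 (degeneration).** As $t\downarrow0$, $\eta(S_t,\mathcal L)\to\eta(S_0,\mathcal L_0)$ in $L^2$ on compact subsets of $S_0$.

*Proof.* Compact subsets of $S_0$ embed in $S_t$ with conformal distortion tending to $1$. Let $e_0$ be the sum of the minimal energies of the components of $S_0$.

Transplant nearly minimizing capped norms from these components to $S_t$. At the two ends of a neck they take values fixed by the monodromy of the neck. The distance between these values does not depend on $t$. Join them by a geodesic across the neck. Since the modulus of the neck tends to infinity, the added energy tends to zero. Hence $\limsup e(S_t,\mathcal L)\le e_0$.

Choose $u_t$ with $E(u_t)\le e(S_t,\mathcal L)+t$, and fix a compact core $\Omega\subset S_0$. Let $m(t)\to\infty$ so slowly that $\Omega$, together with the next $m(t)$ unit cylinders in each end, embeds in $S_t$ with distortion tending to $1$. In each end, one of these cylinders carries energy $O(1/m(t))$. Cut there and apply Lemma 3.1.

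This gives norms $w_t$ on $S_0$ that agree with $u_t$ on $\Omega$ and have total energy at most $e_0+o(1)$. They form a minimizing family on each component. By (3.1), $\partial w_t\to\eta(S_0,\mathcal L_0)$ and $\operatorname{dist}(\partial u_t,\eta(S_t,\mathcal L))\to0$. ∎

### 3.2. Higher dimension

Let $U$ be a smooth connected quasi-projective variety. A local system on $U$ is *quasi-unipotent at infinity* if its pullback to every smooth algebraic curve has quasi-unipotent monodromy at the punctures.

The next theorem is our main external input. It extends the work of Gromov–Schoen [GS] on projective varieties. For the formulation in terms of norms, see [BBT, §10], where (iii) is Proposition 10.37. See also [BDDM, Theorem A] and [DM, Theorems A and C].

**Theorem 3.5.** A semisimple $K$-local system on $U$ that is quasi-unipotent at infinity has a pluriharmonic norm $u$ with the following properties.

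(i) Its pullback to every smooth algebraic curve is harmonic of finite energy.

(ii) Off a closed null set, $u$ locally takes values in an apartment. The sums $\sum_j(\partial u_j)^k$ extend to logarithmic symmetric differentials on a normal crossings compactification. In particular, they are algebraic sections of $\operatorname{Sym}^k\Omega^1_U$.

(iii) Forming these symmetric differentials commutes with pullback of $u$.

**Proposition 3.6.** Let $\mathcal L$ be any rank $r$ $K$-local system on $U$ that is quasi-unipotent at infinity. There is a unique continuous family $\eta(\mathcal L)$ of unordered $r$-tuples of cotangent vectors such that
$$f^*\eta(\mathcal L)=\eta(S,f^*\mathcal L)$$
for every smooth algebraic curve $f:S\to U$. Its power sums $s_k(\mathcal L)$ are algebraic sections of $\operatorname{Sym}^k\Omega_U^1$, and they are additive in exact sequences. If $\eta(\mathcal L)=0$, then the monodromy of $\mathcal L$ is bounded.

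*Proof.* Uniqueness holds because every tangent vector is tangent to a curve.

For existence, first let $\mathcal L$ be semisimple and take $u$ from Theorem 3.5. Power sums embed the space of unordered $r$-tuples of vectors as a closed subset of a vector space. So (ii) shows that $\partial u$ extends continuously to all of $U$. It has the required pullbacks by (i), (iii) and Lemma 3.3. If it vanishes, then $u$ is constant and the monodromy fixes a point.

In general, take the union over the composition factors, and apply Lemmas 3.2 and 2.1(b). ∎

Now let $t:U^+\to\mathbb A^1$ be a smooth morphism from a quasi-projective variety. Put $Z=t^{-1}(0)$ and $U=U^+\setminus Z$. A local system $\mathcal L$ on $U$ gives a local system $\psi\mathcal L$ on $Z$, by transport along small real $t>0$.

**Proposition 3.7 (specialization).** Suppose $\mathcal L$ and $\psi\mathcal L$ are quasi-unipotent at infinity. Then the restriction of $s_k(\mathcal L)$ to $\ker dt$ extends regularly across $Z$, where it equals $s_k(\psi\mathcal L)$.

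*Proof.* Take $z\in Z$ and $0\ne v\in T_zZ$. Choose a smooth locally closed surface $Y\subset U^+$ through $z$, tangent to $v$, on which $t$ is smooth.

Compactify $Y$ and apply semistable reduction. After taking a root of $t$, we obtain over a small disc a family as in Lemma 3.4, with smooth total space. Its sections contain the points at infinity of the fibres $Y_t$. It agrees with the base change of $Y$ near a dense open subset of $Y_0$.

Near a node, the complement of the central fibre is a product of two punctured discs. The two local monodromies there commute and are quasi-unipotent. So the vanishing cycle has quasi-unipotent monodromy too.

By Lemma 3.4, along some sequence $t\downarrow0$,
$$s_k(\mathcal L)|_{Y_t}\longrightarrow s_k(\psi\mathcal L)|_{Y_0}\quad\text{almost everywhere.}$$
The restriction of $s_k(\mathcal L)$ to $\ker dt$ is algebraic, so it has at worst a pole along $Z$. If it had a pole, we could choose $(z,v)$ on which the leading coefficient is nonzero, contradicting the convergence. So it is regular, and the convergence identifies its value on each $v$. ∎

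## 4. The vanishing theorem

Let $\mathcal C$ be a finite tensor category. Let $B$ be a smooth connected affine curve with an étale function $x:B\to\mathbb A^1$. Write $\operatorname{Conf}_n(B)\subset B^n$ for the space of ordered tuples of distinct points, and put $x_i=x(z_i)$.

**Definition.** A *factorizing system* assigns to all objects $a_1,\dots,a_n$ of $\mathcal C$, $n\geq1$, a finite rank complex local system $\mathcal L(a_1,\dots,a_n)$ on $\operatorname{Conf}_n(B)$, subject to four conditions.

(F1) Permuting points and labels together gives isomorphic local systems.

(F2) A short exact sequence in one label gives a short exact sequence of local systems.

(F3) Each local system is quasi-unipotent at infinity.

(F4) Along the locus where $z_1=z_2$ and no other points coincide, with $t=x_1-x_2$,
$$\psi\mathcal L(a_1,a_2,a_3,\dots,a_n)\cong\mathcal L(a_1\otimes a_2,a_3,\dots,a_n).$$

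Since $x$ is étale, the other components of $\{t=0\}$ are disjoint from this locus. We delete them when applying Proposition 3.7.

**Theorem 4.1.** In a factorizing system, all monodromy eigenvalues are algebraic integers.

*Proof.* Suppose that $\xi$ is a non-integral eigenvalue for $\mathcal L(b_1,\dots,b_m)$. By (F2) we may take the $b_i$ simple. By (F4) we may take $m\ge2$, adding the label $\mathbf 1$ if necessary. Put $N=\max(m,4)+2$.

We will use only configurations of at most $N$ points, with labels that are simple or products of two simple objects. These finitely many local systems, together with their isomorphisms and filtrations from (F1), (F2) and (F4), are defined over a finitely generated field containing $\xi$. Embed this field in a $p$-adic field with $|\xi|>1$.

**Spectral measures.** Use $dx_1,\dots,dx_n$ to identify each cotangent space of $\operatorname{Conf}_n(B)$ with $\mathbb C^n$, with coordinates $\lambda_1,\dots,\lambda_n$. Let $\mu(\mathbf z;a_1,\dots,a_n)$ be the counting measure of the tuple $\eta(\mathcal L(a_1,\dots,a_n))$ at $\mathbf z$. By additivity it extends multilinearly to labels in the real Grothendieck ring of $\mathcal C$.

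By the Frobenius–Perron theorem [EGNO, §3.3], this ring contains an element $\omega$ with strictly positive coefficients on all simple objects, such that
$$a\,\omega=\operatorname{FPdim}(a)\,\omega\quad\text{for all }a,\qquad\operatorname{FPdim}(\omega)=1.$$
In particular $\omega^2=\omega$. Put
$$\mu_n(\mathbf z)=\mu(\mathbf z;\omega,\dots,\omega).$$
This is a positive measure of finite support, equivariant under permutations. Integrals of polynomials in $\lambda$ against it are regular functions of $\mathbf z$. These integrals determine the measure, since its support is finite.

The kernel of $d(x_1-x_2)$ is spanned by $\partial_1+\partial_2,\partial_3,\dots,\partial_n$. So Proposition 3.7, (F4) and $\omega^2=\omega$ give, for every polynomial $f$,
$$\left.\int f(\lambda_1+\lambda_2,\lambda_3,\dots,\lambda_n)\,d\mu_n(\mathbf z)\right|_{z_1=z_2}=\int f\,d\mu_{n-1}(z_2,\dots,z_n).\tag{4.1}$$
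This includes the assertion that the integral on the left extends regularly to the locus where only $z_1$ and $z_2$ coincide.

**Step 1: the distribution of $\lambda_i$ depends only on $z_i$.** Fix $z\in B$ and $k\ge0$. For $1\le n\le N-1$ put
$$F_n(w_1,\dots,w_n)=\int\lambda_1^k\,d\mu_{n+1}(z,w_1,\dots,w_n).$$
This function is symmetric. By (4.1) it extends across the general points of the diagonals $w_i=w_j$. By Hartogs' theorem it then extends holomorphically to $(B\setminus\{z\})^n$, and
$$F_n(w,w,w_3,\dots,w_n)=F_{n-1}(w,w_3,\dots,w_n).$$

Let $n\le N-3$ and fix $n-1$ of the variables. As functions of the remaining variables, $F_n,F_{n+1},F_{n+2}$ become symmetric functions $g_1,g_2,g_3$ of one, two and three variables, with
$$g_2(w,w)=g_1(w),\qquad g_3(v,v,w)=g_2(v,w).$$
Let $c_j(w)$ be the common value of the first partial derivatives of $g_j$ at $(w,\dots,w)$. Differentiate the second identity at $v=w$. The derivative in $v$ gives $2c_3=c_2$, and the derivative in $w$ gives $c_3=c_2$. Hence $c_2=0$, and the first identity gives $c_1=2c_2=0$.

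So $F_n$ is constant, and its value does not depend on $n$. Consequently, for $2\le n\le N-2$, the distribution of $\lambda_i$ under $\mu_n(\mathbf z)$ is a measure $\nu(z_i)$ depending only on $z_i$. Computing $\nu(z)$ from $\mu_2(z,w)$ with $w$ away from $z$ shows that its support is locally bounded in $z$.

**Step 2: $\nu(z)$ is supported at $0$.** Let $2\le n\le4$. By Step 1 and the positivity of $\omega$, every tuple contributing to $\mu_n$ is locally bounded on $B^n$, including near the diagonals. Its power sums extend holomorphically to $B^n$, so the tuple extends continuously. Hence $\mu_n$ extends continuously to $B^n$, and (4.1) continues to hold there.

The measure $\mu_4(z,z,z,z)$ is invariant under permutations of the $\lambda_i$. By (4.1), applied up to twice, each of
$$\lambda_1,\qquad\lambda_1+\lambda_2,\qquad\lambda_1+\lambda_2+\lambda_3$$
has distribution $\nu(z)$ under it. Put $\alpha=\int|\lambda_1|^2\,d\mu_4$ and $\beta=\int\lambda_1\overline{\lambda_2}\,d\mu_4$. Comparing the three mean squares gives
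$$\alpha=2\alpha+2\beta=3\alpha+6\beta .$$
Hence $\alpha=0$, and $\nu(z)$ is supported at $0$.

**Conclusion.** The measure $\mu_m(\mathbf z)$ is supported at $0$ for all $\mathbf z$. All coefficients of $\omega$ are positive, so $\eta(\mathcal L(b_1,\dots,b_m))=0$. By Proposition 3.6 its monodromy is bounded. This contradicts $|\xi|>1$. ∎

## 5. Braid groups

We use Etingof's extension of Vafa's theorem [E]: *in a braided finite tensor category, the double braidings are quasi-unipotent, and so is the twist $\theta$ if the category is ribbon.*

We also use the standard description of local braid monodromy. Let $z_1(s),\dots,z_n(s)$ be distinct meromorphic germs at $s=0$. The orders of the differences $z_i-z_j$ group the points into nested clusters. The braid traced over a small circle about $0$ is a product of powers of the full twists on these clusters, and these twists commute.

*Proof of Theorem A.* Let $P$ be a projective generator and $B=\mathbb A^1$. The action of coloured braids on $\operatorname{Hom}(P,a_1\otimes\dots\otimes a_n)$ defines local systems $\mathcal L(a_1,\dots,a_n)$.

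The braiding gives (F1). Exactness of $\otimes$ and of $\operatorname{Hom}(P,-)$ gives (F2). The hexagon axioms give (F4).

The full twist on $a_1\otimes\dots\otimes a_j$ is the product of the commuting double braidings of $a_1\otimes\dots\otimes a_{i-1}$ with $a_i$, for $2\le i\le j$. It is therefore quasi-unipotent, which gives (F3).

By Theorem 4.1, pure braids have integral eigenvalues on $\operatorname{Hom}(P,X^{\otimes n})$. Every braid has a pure power, and $\operatorname{End}(X^{\otimes n})$ acts faithfully on this space. ∎

## 6. Mapping class groups

Let $\mathcal C$ be modular. We first note that $\delta$ is a root of unity. On the nonzero space $\operatorname{Hom}(\mathbf1,\mathbf H)$, Lyubashenko's operators satisfy $\mathsf S^4=1$ and $(\mathsf S\mathsf T)^3=\delta^{\pm1}\mathsf S^2$, where $\mathsf T$ is induced by the twist [Ly]. Since $\mathsf T$ is quasi-unipotent, the claim follows by taking determinants.

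We use the TQFT $V$ of [DGGPR1]. In the semisimple case it is the Reshetikhin–Turaev theory, and in general it yields Lyubashenko's mapping class group representations [DGGPR2]. Call a $\mathcal C$-coloured ribbon graph *admissible* if some edge has a projective colour. The following facts are in [DGGPR1, §§3–4]. Gluing holds up to powers of $\delta$ that do not depend on the graphs.

(T1) $V$ is a symmetric monoidal functor on cobordisms with ribbon graphs. It is defined whenever each component disjoint from the incoming boundary contains an admissible graph. It respects the skein relations of $\mathcal C$.

(T2) For $\Sigma$ of genus $g$, there is an isomorphism, natural in the colours,
$$V(\Sigma;a_1,\dots,a_n)\cong\operatorname{Hom}(\mathbf H^{\otimes g}\otimes a_1\otimes\dots\otimes a_n,\mathbf 1)^*.$$
This space is spanned by the admissible graphs in any fixed connected 3-manifold bounded by $\Sigma$.

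(T3) Let $G$ be a projective generator and $P$ a projective object. There is a morphism $f:P\to G^*\otimes G\otimes P$ with the following property. Surgery on a framed knot passing near a $P$-coloured edge can be replaced, up to a power of $\delta$, by a $G$-coloured arc that follows the knot and has both ends attached to that edge by the coupon $f$. This is the "red-to-blue" operation.

(T4) If an admissible graph $\Theta$ lies in a ball in $M\setminus L$, then
$$V(M,L\sqcup\Theta)=I_{\mathcal C}(M,L)\,V(S^3,\Theta).$$
For some $\Theta$ we have $V(S^3,\Theta)\neq0$.

Let $\Sigma$ have framed points $p_0,\dots,p_n$ coloured by $P,a_1,\dots,a_n$, with $P$ projective. Framed pure braids of $p_1,\dots,p_n$ in $\Sigma\setminus\{p_0\}$ act on the state space. They form a finitely generated group of operators $\Pi$.

**Proposition 6.1.** All eigenvalues of elements of $\Pi$ are algebraic integers.

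*Proof.* Choose a complex structure on $\Sigma$ and a nonconstant rational function $x$. Let $B$ be the complement of $p_0$ and of the poles and critical points of $x$. Frame the points of $B$ by the direction in which $dx$ is real and positive. The spaces $V(\Sigma;P,a_1,\dots,a_n)$ then form local systems on $\operatorname{Conf}_n(B)$, in which a path acts through its framed braid in $\Sigma\times[0,1]$.

Condition (F1) is clear. Condition (F2) follows from (T2), because a short exact sequence splits after tensoring with $P$. Condition (F4) is the skein relation identifying two parallel strands with one strand coloured by their tensor product.

For (F3), a punctured curve germ in $\operatorname{Conf}_n(B)$ has a limit in $\Sigma^n$. Its framed braid is supported in small discs about the limit points. Count $p_0$ as a stationary strand. As in Section 5, the framed braid is a product of commuting powers of full ribbon twists on clusters and on single strands. Each such twist acts as $\theta$ on a tensor product of colours, so it is quasi-unipotent.

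Thus Theorem 4.1 applies. Every pure braid in $\Sigma\setminus\{p_0\}$ can be moved into $B$. A change of framing multiplies its operator by twists $\theta_{a_i}$, which are central in $\Pi$ and quasi-unipotent. ∎

*Proof of Theorem B.* A mapping class that permutes points of equal colour has a pure power, so we consider only pure classes.

We may also assume that one colour is projective. Indeed, let $P\to\mathbf 1$ be the projective cover. By (T2) it induces a surjection
$$V(\Sigma;P,a_1,\dots,a_n)\to V(\Sigma;a_1,\dots,a_n),$$
and this is equivariant for the surjection of mapping class groups that forgets $p_0$.

Let $\Gamma$ be the group of all operators on $V_0=V(\Sigma;P,a_1,\dots,a_n)$ defined by mapping classes, including their multiples by powers of $\delta$. It is finitely generated. Let $\mathcal T\subset\Gamma$ be the set of operators defined by Dehn twists. This set generates $\Gamma$ and is invariant under conjugation. We need two facts about it.

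**(a) Each element of $\mathcal T$ is quasi-unipotent.** A simple closed curve bounds a disc in some handlebody with boundary $\Sigma$. The Dehn twist extends over this handlebody. Up to a fixed power of $\delta$, it acts on a graph in the handlebody by inserting $\theta^{\pm1}$ on the strands crossing the disc. These graphs span $V_0$, and $\theta$ is quasi-unipotent.

**(b) The elements of $\mathcal T$ factor through one braid representation.** Add two points next to $p_0$, coloured by $G^*$ and $G$. Let $V_1$ be the new state space and $\Pi$ its group of framed braid operators. The coupon $f$ of (T3) and the evaluation $G^*\otimes G\to\mathbf 1$ give fixed linear maps $\iota:V_0\to V_1$ and $\epsilon:V_1\to V_0$.

The mapping cylinder of the Dehn twist about $\gamma$ is obtained from $\Sigma\times[0,1]$ by $\pm1$ surgery on $\gamma\times\{\frac12\}$. Join the new points to $\gamma$ by an embedded arc. Let $b\in\Pi$ move the $G$-coloured point along this arc, once around $\gamma$, and back, with the framing that matches the surgery. By (T3), the Dehn twist acts as $\epsilon\, b\,\iota$ up to a power of $\delta$. Therefore
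$$\mathcal T\subset\{\delta^j\,\epsilon\, b\,\iota:\ j\in\mathbb Z,\ b\in\Pi\}.\tag{6.1}$$

Now suppose $\varphi\in\Gamma$ has a non-integral eigenvalue $\xi$. It occurs on some irreducible subquotient $W$ of $V_0$. The data $\Gamma,\Pi,\iota,\epsilon,W,\xi$ are defined over a finitely generated field. Embed it in a $p$-adic field with $|\xi|>1$.

By Proposition 6.1 and Lemma 2.1(b), $\Pi$ is bounded. By (6.1), $\mathcal T$ is bounded. By Burnside's theorem, there is an $\ell$ such that the products of at most $\ell$ elements of $\mathcal T$ span $\operatorname{End}(W)$.

These products form a bounded spanning set that is invariant under conjugation by $\varphi$. So the eigenvalues of this conjugation have absolute value $1$. Equivalently, all eigenvalues of $\varphi$ on $W$ have the same absolute value. By (a), $\det(\varphi|_W)$ is a root of unity. Hence $|\xi|=1$, a contradiction.

Applying this to $\varphi^{-1}$ as well shows that the eigenvalues are units. A semisimple $\mathcal C$ is defined over a number field [ENO, DHW], so Lemma 2.1(c) gives the lattice. ∎

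## 7. Three-manifolds

*Proof of Theorem C.* The manifold $M$ has an open book with connected binding [My]. The link $L$ can be isotoped to a closed braid with respect to it [Sk, Pav].

Write $M=X\cup R$, where the solid torus $R$ is a neighbourhood of the binding. Then $X$ is the mapping torus of a diffeomorphism $\varphi$ of a page. It is the identity near the boundary, and it permutes framed points, coloured by $a_1,\dots,a_n$, that sweep out $L$.

Cap the page with a disc centred at $p_0$, obtaining a closed surface $\Sigma$. For each projective colour $P$ at $p_0$, the mapping cylinder defines an operator $\varphi_P$ on $V(\Sigma;P,a_1,\dots,a_n)$. These operators are natural in $P$. For a simple object $c$, let $Q_c$ be the projective cover of $c^*$. We claim that, for some integer $j$,
$$I_{\mathcal C}(M,L)=\delta^j\sum_{c\ \text{simple}}\dim(c)\,\operatorname{Tr}(\varphi_{Q_c}).\tag{7.1}$$
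In the semisimple case this is the usual surgery formula. We prove it in general.

For $P$ projective and $h\in\operatorname{End}(P)$, let $v(P,h)\in V(T^2)$ be the vector of $D^2\times S^1$ with its core coloured by $P$ and carrying the coupon $h$. These vectors span $V(T^2)$. Indeed, given an admissible graph in the solid torus, push a projective edge through a meridian disc and cut along that disc. The tensor product of the colours crossing the disc is then projective. By additivity and cyclicity, it suffices to take $P=Q_c$ for simple $c$.

View $(X,L)$ as a cobordism from $T^2$ to the empty surface. It defines a functional $\Phi$ on $V(T^2)$. A connected surface with a projectively coloured point is dualizable in the cobordism category of (T1). So the invariant of its mapping torus is a trace, and
$$\Phi(v(Q_c,h))=\operatorname{Tr}\big(V(h)\,\varphi_{Q_c}\big),$$
up to a power of $\delta$ that does not depend on $c$ or $h$.

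The algebra $\operatorname{End}(Q_c)$ is local, so $h$ is a scalar $h_0$ plus a nilpotent element. The nilpotent part commutes with $\varphi_{Q_c}$ and contributes nothing to the trace. Thus
$$\Phi(v(Q_c,h))=h_0\operatorname{Tr}(\varphi_{Q_c}).$$

Apply the same calculation to the mapping torus $X_b$ of the identity of a disc with one point of simple colour $b$. Its functional $\Phi_b$ satisfies
$$\Phi_b(v(Q_c,h))=h_0\dim\operatorname{Hom}(Q_c\otimes b,\mathbf 1),$$
which is $h_0$ if $b\cong c$ and $0$ otherwise. Hence, up to a power of $\delta$,
$$\Phi=\sum_c\operatorname{Tr}(\varphi_{Q_c})\,\Phi_c .$$

Evaluate both sides on the solid torus $R$, with the graph $\Theta$ of (T4) placed in a small ball. On the left, $X\cup R=M$. On the right, $X_c\cup R$ is $S^3$ containing a zero-framed unknot coloured by $c$. Using (T4) and dividing by $V(S^3,\Theta)$ gives (7.1).

The traces in (7.1) are algebraic integers by Theorem B. The dimensions are algebraic integers because $\dim$ is a character of the Grothendieck ring, which is finite over $\mathbb Z$. Finally, $\delta$ is a root of unity. ∎

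## 8. Consequences

**Corollary 8.1.** For every spherical fusion category $\mathcal A$ and every closed connected oriented 3-manifold $M$, the number $\dim(\mathcal A)\cdot TV_{\mathcal A}(M)$ is an algebraic integer.

*Proof.* By [TV], it equals $I_{\mathcal Z(\mathcal A)}(M)$, where $\mathcal Z(\mathcal A)$ is the Drinfeld centre. ∎

**Corollary 8.2.** Let $\mathcal C$ be a braided fusion category. Its braid group representations preserve lattices over rings of algebraic integers. If every Galois conjugate of $\mathcal C$ is unitarizable as a fusion category, then all these representations have finite image.

*Proof.* The category is defined over a number field [ENO]. The first claim follows from Theorem A and Lemma 2.1(c).

Every braiding on a unitary fusion category is unitary [Ga]. So under the hypothesis, the image is bounded in every complex embedding. A group that preserves a lattice and is bounded in every complex embedding is finite. ∎

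The Property F conjecture [NR] predicts finite braid group images for weakly integral categories. This is known for weakly group-theoretical categories [GN]. Every Galois conjugate of a weakly integral category is weakly integral, and hence pseudo-unitary [ENO]. Corollary 8.2 therefore reduces this direction of the conjecture to the conjecture that pseudo-unitary fusion categories are unitarizable. We do not prove that conjecture here.
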